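\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\p{\partial}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\i{\sqrt{-1}}
\def\D{\Delta}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\cA{{\mathcal A}}
\def\cQ{{\mathcal Q}}
\def\Hess{\operatorname{Hess}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[Optimal regularity of the Mabuchi distance]{On the optimal regularity of the distance in the space of K\"ahler potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the square of Mabuchi's distance on the space of K\"ahler potentials is of class $C^{2,1}$, and that on every compact K\"ahler manifold it fails to be $C^3$. This replaces Chen's $C^1$ theorem by the optimal statement. The estimate does not depend on the geometry of the manifold and holds at every point of the metric completion. We also construct Jacobi fields along every weak geodesic whose end points have bounded Laplacian, and prove the second variation formula. As a consequence we obtain a Hessian comparison theorem with an explicit Poisson bracket term.
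\end{abstract}

\maketitle

\section{Introduction}

Fix a compact connected K\"ahler manifold $(M,\omega)$ of dimension $n$, scaled so that $\int_M\omega^n=1$. We write $dd^c=\i\p\bar\p$ and $\omega_\phi=\omega+dd^c\phi$. On
\[
\cH=\{\phi\in C^\infty(M):\omega_\phi>0\}
\]
one has Mabuchi's Riemannian metric $\|f\|^2_\phi=\int_Mf^2\omega_\phi^n$ \cite{Mabuchi}, with distance function $d$. Put
\[
|\nabla f|^2_\phi=g_\phi^{j\bar k}f_jf_{\bar k},\qquad \{f,h\}_\phi=\Im\big(g_\phi^{j\bar k}f_jh_{\bar k}\big).
\]
Formally $\cH$ is a symmetric space, in which an orthonormal pair $f,h$ has sectional curvature $-\|\{f,h\}\|^2_\phi$ \cite{Mabuchi, Semmes, Donaldson}. Let $U=(0,1)\times\R/2\mathbb Z$, with complex coordinate $w=(t+\i y)/2$, and regard a path $u_t$ as a function $u$ on $M\times U$. Semmes and Donaldson showed that the geodesic equation $\ddot u=|\nabla\dot u|^2_{u_t}$ can be written as
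\begin{equation}\label{E-hcma}
\Omega^{n+1}=0,\qquad \Omega=\pi^*\omega+dd^cu\geq 0,
\end{equation}
where $\pi$ is the projection to $M$.

Chen \cite{Chen} solved \eqref{E-hcma} with bounded mixed second derivatives for any two end points in $\cH$. He deduced that $d$ is a metric and that it is of class $C^1$ \cite[Theorem 6]{Chen}. Calabi and Chen \cite{CC} proved that it has nonpositive curvature in the sense of Alexandrov. W. He \cite{He} showed that the space $\cH_{1,1}$ of $\omega$-plurisubharmonic functions with bounded Laplacian is geodesically convex, and asked about its geometry and its relation to the completion of $\cH$. The metric part of this question was settled by Darvas \cite{Darvas17, Darvas15}: the completion is the finite energy class $\cE^2$, and it is a CAT(0) space.

The differential geometry of these spaces has remained largely formal. Geodesics with smooth end points are $C^{1,1}$ \cite{CTW} but in general not $C^2$ \cite{LV, DL}, and $\omega_{u_t}$ can degenerate on open sets \cite{XY}. So the implicit function theorem does not apply to \eqref{E-hcma}, except in perturbative situations such as \cite{CFH}. The Jacobi fields used in \cite{CC, Lempert} are those of an elliptic approximation. To our knowledge, Chen's theorem has remained the best regularity result for $d$ at an arbitrary pair of points. In this paper we determine the optimal regularity.

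For $\phi\in\cE^2$, let $V_\phi$ be the Banach space of functions $f$ such that
\[
|f|\leq\lambda,\qquad -\lambda\,\omega_\phi\leq dd^cf\leq\lambda\,\omega_\phi
\]
for some $\lambda$, the least such $\lambda$ being the norm. If $\phi\in\cH$, then $V_\phi$ consists of all functions with bounded mixed second derivatives, and it contains $C^2(M)$. For $\Phi=(\phi_0,\phi_1)$, give $V_\Phi=V_{\phi_0}\times V_{\phi_1}$ the maximum norm, and set
\[
d(\Phi)=d(\phi_0,\phi_1),\qquad D(\Phi)=\tfrac12d(\Phi)^2.
\]

\begin{thm}\label{T-main}
\begin{enumerate}
\item For any $\Phi\in\cE^2\times\cE^2$, the function $F\mapsto D(\Phi+F)$ is twice Fr\'echet differentiable on the ball $\|F\|_{V_\Phi}<1/2$. The norms of $D'$ and $D''$, and the Lipschitz constant of $D''$, are at most $C(n)(1+d(\Phi))$. In particular $d^2$ is locally $C^{2,1}$ on $\cH\times\cH$ with respect to the $C^2$ norm.
\item On every $(M,\omega)$ there are $\phi_0,\phi_1\in\cH$ and smooth functions $f_1,f_2,f_3$ such that
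\[
s\longmapsto\frac{\p^2}{\p r_1\p r_2}\Big|_{r_1=r_2=0}D(\phi_0+r_1f_1+r_2f_2+sf_3,\ \phi_1)
\]
is not differentiable at $s=0$. In particular $d^2(\cdot,\phi_1)$ is not $C^3$.
\end{enumerate}
\end{thm}

The second derivative is the one that Riemannian geometry predicts, even if the end points are degenerate. Let $u$ be the geodesic with end points $\Phi\in\cH_{1,1}\times\cH_{1,1}$. We write $\omega_t=\omega_{u_t}$, and $[X_i]_0^1=X_1-X_0$. For $F=(f_0,f_1)\in V_\Phi$ set
\begin{equation}\label{E-hess}
\Hess D(F,F)=D''(F,F)+\Big[n\int_M\dot u_i\,\i\p f_i\wedge\bar\p f_i\wedge\omega_i^{n-1}\Big]_0^1 .
\end{equation}
On $\cH\times\cH$ this is the Hessian for the Levi-Civita connection, since the line $\phi+sf$ has acceleration $-|\nabla f|^2_\phi$. Define the index form
\[
I(v)=\int_{M\times U}\i\p v\wedge\bar\p v\wedge\Omega^n
\]
for $v$ in the algebra $\cA$ of Section \ref{S-jacobi}, which contains $C^\infty(M\times[0,1])$. Along a smooth geodesic in $\cH$ this is the classical expression
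\[
\int_0^1\big(\|\nabla_tv\|^2_{u_t}+\|\{v,\dot u\}\|^2_{u_t}\big)dt .
\]

\begin{thm}\label{T-jacobi}
Let $\Phi\in\cH_{1,1}\times\cH_{1,1}$ and $\|F\|_{V_\Phi}\leq1$. Let $u^s$ be the geodesic with end points $\Phi+sF$, where $|s|\leq1$. Then $J=\lim_{s\downarrow0}(u^s-u)/s$ exists everywhere, and it has the following properties.
\begin{enumerate}
\item For each $t$, the element $J_t\in L^\infty(\omega_t^n)$ depends linearly on $F$, and
\[
\int_M|u^s_t-u_t-sJ_t|\,\omega_t^n\leq\frac n2s^2,\qquad \lim_{s\to0}\frac{d(u_t^s,u_t)}{|s|}=\|J_t\|_{u_t}.
\]
\item $J$ solves the Jacobi equation $dd^c(J\,\Omega^n)=0$.
\item $\Hess D(F,F)=\inf\{I(v):v\in\cA,\ v_0=f_0,\ v_1=f_1\}$. Every minimizing sequence converges to $J$. More precisely, every competitor $v$ satisfies
\[
\sup_t\|v_t-J_t\|^2_{u_t}\leq4\big(I(v)-\Hess D(F,F)\big).
\]
\end{enumerate}
\end{thm}

Nonpositive curvature corresponds to the inequality $\Hess\frac12d^2(\psi,\cdot)\geq\|\cdot\|^2$. With the second variation formula one can improve this by a curvature term, at any distance.

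\begin{thm}\label{T-curv}
Let $\psi\in\cE^2$ and $Q=\frac12d^2(\psi,\cdot)$. At every $\phi\in\cH$ and for all smooth $f,h$ we have $\Hess Q(f,f)\geq\|f\|_\phi^2$ and
\[
\big(Q'(\{f,h\}_\phi)\big)^2\leq\big(\Hess Q(f,f)-\|f\|_\phi^2\big)\big(\Hess Q(h,h)+2\|h\|_\phi^2\big).
\]
\end{thm}

\begin{rmk}
In a finite dimensional symmetric space the eigenvalues of $\Hess Q$ have the form $x\coth x$, and the corresponding inequality is $x^2\leq(x\coth x-1)(x\coth x+2)$. Its two sides agree to leading order both as $x\to0$ and as $x\to\infty$.
\end{rmk}

All the positive results rest on the following a priori estimate.

\begin{thm}\label{T-estimate}
Let $\Sigma\subset\R^m$ be an $m$-simplex, and let $s\mapsto\Phi^s=(\phi^s_0,\phi^s_1)$ be an affine map from $\Sigma$ to $\cE^2\times\cE^2$. Suppose that $\phi_i^s\leq\phi_i^{s'}+B$ for $i=0,1$ and all $s,s'\in\Sigma$, where $B>0$. Then $D(\Phi^s)$ is locally $C^{2,1}$ in the interior of $\Sigma$, and
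\[
|\nabla_s^kD(\Phi^s)|\leq C(n,m)\,\frac{B\,(B+d(\Phi^s))}{\operatorname{dist}(s,\p\Sigma)^k},\qquad k=1,2,3,
\]
where the case $k=3$ holds almost everywhere.
\end{thm}

The proof does not differentiate the equation. The differential of $D$ is given by the velocities at the two ends of the geodesic. The inward velocities are concave functions of $s$, while their mean values are polynomials in $s$. A second difference which has a sign is controlled in $L^1$ by its mean, and this gains two derivatives at once.

The concavity of envelopes in their data is classical. It underlies the second order estimate of Bedford and Taylor \cite{BT76}, and it is used in the first order differentiability theorem of Berman and Boucksom \cite{BB}. For degenerate end points, the Laplacian estimate of \cite{He} is what justifies our boundary computations, and no bound on $\ddot u$ is needed. The example in Theorem \ref{T-main} starts from obstacles which touch their envelope along a curve. Related configurations were used by Ross and Witt Nystr\"om \cite{RWN} and by Xiao and Yao \cite{XY} to produce degenerate solutions of \eqref{E-hcma}, and \cite{XY} also places such a configuration in a coordinate ball of an arbitrary manifold.

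\section{The a priori estimate}\label{S-estimate}

We use the following known facts; see \cite{Darvas19} for an exposition. Recall the Monge-Amp\`ere energy $E$, which satisfies
\[
E(\psi)-E(\phi)=\frac1{n+1}\sum_{j=0}^n\int_M(\psi-\phi)\,\omega_\psi^j\wedge\omega_\phi^{n-j}.
\]
\begin{itemize}
\item[(F1)] For bounded end points, the geodesic $u$ is the largest $y$-independent $\pi^*\omega$-plurisubharmonic function with boundary values at most $\phi_0,\phi_1$. It attains these values, solves \eqref{E-hcma}, is convex in $t$, and satisfies $|\dot u|\leq\sup|\phi_1-\phi_0|$. The function $E(u_t)$ is affine in $t$ \cite{Bern, Darvas19}. By the first statement, $u$ is a $1$-Lipschitz function of the end points in the sup norm.
\item[(F2)] If $\phi_0,\phi_1\in\cH_{1,1}$, then $0\leq\omega_t\leq C\omega$ with $C$ independent of $t$ \cite{He}. In particular $u$ is continuous.
\item[(F3)] If $\phi_0,\phi_1\in\cH_{1,1}$, then $d(\phi_0,\phi_1)^2=\int_M\dot u_i^2\,\omega_i^n$ for $i=0,1$, where $\dot u_i$ are the one-sided derivatives \cite{Darvas15, DNL}. Hence $d(\phi_0,\phi_1)\leq\sup|\phi_1-\phi_0|$.
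\item[(F4)] Every element of $\cE^2$ is a decreasing limit of elements of $\cH$ \cite{BK}, and every such sequence converges for $d$ \cite{Darvas17}.
\end{itemize}

By (F2) and the continuity of the Bedford-Taylor products \cite{BT82}, as $t\to0$ we have
\begin{equation}\label{E-weak}
\omega_t^j\wedge\omega_0^l\to\omega_0^{j+l}\ \text{ weakly$^*$ in }L^\infty,\qquad \frac{u_t-u_0}t\to\dot u_0\ \text{ in }L^1(\omega^n).
\end{equation}
So we may pass to the limit in the product of these two quantities. The same holds at $t=1$. Applying this to $(E(u_t)-E(u_0))/t$, and likewise at the other end, we find that for end points in $\cH_{1,1}$,
\begin{equation}\label{E-mean}
\int_M\dot u_0\,\omega_0^n=\int_M\dot u_1\,\omega_1^n=E(\phi_1)-E(\phi_0).
\end{equation}

Given a family $\Phi^s$, let $u^s$ be the corresponding geodesics, and let $\omega_{i,s}=\omega+dd^c\phi_i^s$. The next lemma is Chen's first variation formula, extended to $\cH_{1,1}$.

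\begin{lem}\label{L-first}
If $\Phi^s=\Phi^0+s(f_0,f_1)$ lies in $\cH_{1,1}\times\cH_{1,1}$ for $0\leq s\leq1$, then
\[
D(\Phi^1)-D(\Phi^0)=\int_0^1\Big[\int_Mf_i\,\dot u_i^s\,\omega_{i,s}^n\Big]_0^1ds .
\]
\end{lem}

\begin{proof}
Suppose first that the end points are in $\cH$. By \cite{Chen}, the equation $(\ddot u-|\nabla\dot u|_{u_t}^2)\omega_{u_t}^n=\epsilon\,\omega^n$ has a unique smooth solution with boundary values $\Phi^s$. It is bounded in $C^1$ uniformly in $s$ and $\epsilon\leq 1$, and it converges in $C^1$ to $u^s$ as $\epsilon\to0$. The equation is elliptic with invertible linearization, so the solution is smooth in $s$. It is a critical point of
\[
\int_0^1\int_M\big(\tfrac12\dot u^2\omega_{u_t}^n+\epsilon u\,\omega^n\big)dt .
\]
Hence the $s$-derivative of the critical value is the boundary term $[\int_Mf_i\dot u_i\,\omega_{i,s}^n]_0^1$. The critical value tends to $D(\Phi^s)$. We integrate in $s$ and let $\epsilon\to0$.

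In general, approximate the four potentials in $\Phi^0,\Phi^1$ uniformly by elements of $\cH$. By dominated convergence it suffices to show that $\dot u_0\,\omega_0^n$ varies weakly continuously under uniform convergence of end points in $\cH_{1,1}$; the other end is symmetric. For fixed $\delta>0$ let $q_\delta=(u_\delta-u_0)/\delta$. Then $q_\delta\,\omega_0^n$ varies weakly continuously. The measure $(q_\delta-\dot u_0)\omega_0^n$ is nonnegative, and its mass varies continuously by \eqref{E-mean}. For the limiting end points this mass tends to $0$ with $\delta$. The assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-estimate}]
After a translation and a dilation we may assume that $\Sigma$ contains the ball $|s|\leq4$. We then have to bound the derivatives on $|s|<1/2$ by $CBL$, where $L=B+d(\Phi^0)$. Throughout the proof $C=C(n,m)$.

Assume first that all $\phi_i^s$ lie in $\cH_{1,1}$. A convex combination of two geodesics is a competitor in (F1) for the same convex combination of their end points. Hence $u^s$ is concave in $s$ at each point. Since $\phi_i^s$ is affine in $s$, the functions
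\[
a_0^s=\dot u_0^s=\lim_{t\downarrow0}\frac{u_t^s-\phi_0^s}t,\qquad a_1^s=-\dot u_1^s=\lim_{t\downarrow0}\frac{u_{1-t}^s-\phi_1^s}t
\]
are concave in $s$ at each point of $M$.

Fix $i$, and write $a^s=a_i^s$ and $\mu=\omega_{i,0}^n$. The form $\omega_{i,s}$ is affine in $s$ and nonnegative for $|s|\leq4$. Therefore $\frac12\omega_{i,0}\leq\omega_{i,s}\leq\frac32\omega_{i,0}$ for $|s|\leq2$, and on this ball
\[
\omega_{i,s}^n=\rho^s\mu,\qquad 2^{-n}\leq\rho^s\leq2^n .
\]
Here $\rho^s$ is a polynomial in $s$ of degree at most $n$, so its coefficients are functions bounded by $C$. By (F3),
\[
\|a^s\|_{L^1(\mu)}\leq2^nd(\Phi^s)\leq CL,\qquad |s|\leq2 .
\]
For $|s|\leq1$, a unit vector $e$ and $0<\lambda\leq1$, concavity gives
\[
a^{s+e}-a^s\leq\frac{a^{s+\lambda e}-a^s}\lambda\leq a^s-a^{s-e}.
\]
It follows that
\begin{equation}\label{E-lip}
\|a^{s+h}-a^s\|_{L^1(\mu)}\leq CL|h|,\qquad |s|,|h|\leq1 .
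\end{equation}

By \eqref{E-mean},
\[
p(s)=\int_Ma^s\rho^s\,d\mu=\pm\big(E(\phi_1^s)-E(\phi_0^s)\big)
\]
is a polynomial of degree at most $n+1$. It is bounded by $CL$ for $|s|\leq 2$, and hence so are its coefficients. We compute
\[
\begin{split}
\int_M(2a^s-a^{s+h}-a^{s-h})\rho^s\,d\mu={}&2p(s)-p(s+h)-p(s-h)\\
&+\sum_\pm\int_M(a^{s\pm h}-a^s)(\rho^{s\pm h}-\rho^s)\,d\mu\\
&+\int_Ma^s(\rho^{s+h}+\rho^{s-h}-2\rho^s)\,d\mu .
\end{split}
\]
Each line on the right is at most $CL|h|^2$; for the second line we use \eqref{E-lip}. The integrand on the left is nonnegative and $\rho^s\geq2^{-n}$. Therefore
\begin{equation}\label{E-key}
\|a^{s+h}+a^{s-h}-2a^s\|_{L^1(\mu)}\leq CL|h|^2,\qquad |s|,|h|\leq1 .
\end{equation}

By \eqref{E-lip} and \eqref{E-key}, for any bounded function $b$ the function $s\mapsto\int_Mb\,a^sd\mu$ has $C^{1,1}$ norm at most $CL\sup|b|$ on $|s|<1$. Restoring the index $i$, Lemma \ref{L-first} gives
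\[
\frac{\p}{\p s_j}D(\Phi^s)=-\sum_{i=0,1}\int_M\frac{\p\phi_i^s}{\p s_j}\,\rho_i^s\,a_i^s\,d\mu_i .
\]
The functions $\p\phi_i^s/\p s_j$ are independent of $s$ and bounded by $B$. Expanding $\rho_i^s$ into monomials, we see that the right side has $C^{1,1}$ norm at most $CBL$. This is the required estimate.

Now consider the general case. Fix $i$ and let $\psi^0,\dots,\psi^m$ be the values of $\phi_i^s$ at the vertices of $\Sigma$. Choose $\chi_k^j\in\cH$ decreasing to $\psi^j$ as $k\to\infty$. Let $\widetilde\max$ be a regularized maximum of $m+1$ variables. That is, it is smooth, convex and nondecreasing, it commutes with adding constants, it lies between $\max$ and $\max+B$, and it equals $\max$ when one entry exceeds all others by $2B$. Put
\[
\psi_k^j=\widetilde\max\big(\chi_k^j,\ (\chi_k^l-3B)_{l\neq j}\big)\in\cH .
\]
Then $\psi_k^j$ decreases to $\psi^j$, and $|\psi_k^j-\psi_k^l|\leq4B$. These vertices define affine families $\Phi_k^s$ in $\cH\times\cH$ which decrease to $\Phi^s$. By (F4) we have $D(\Phi_k^s)\to D(\Phi^s)$, and the uniform $C^{2,1}$ bound passes to the limit. The same approximation shows that $|d(\Phi^s)-d(\Phi^{s'})|\leq8B$.
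\end{proof}

\section{Jacobi fields and the second variation}\label{S-jacobi}

In this section $\Phi$, $F$ and $u^s$ are as in Theorem \ref{T-jacobi}, and $T=\Omega^n$.

\begin{proof}[Proof of Theorem \ref{T-jacobi} (1)]
At each point $u^s$ is concave and $1$-Lipschitz in $s$. So it has right and left derivatives $J=J^+\leq J^-$ at $s=0$, and $u^s-u\leq sJ^\pm$ for all $s$.

Fix $t$. By (F2), both $u_t$ and $u_t^s$ lie in $\cH_{1,1}$. Let $\xi^s$ be the initial velocity of the geodesic from $u_t$ to $u_t^s$. By convexity and \eqref{E-mean},
\[
\xi^s\leq u_t^s-u_t\leq sJ_t^\pm,\qquad \int_M\xi^s\,\omega_t^n=E(u_t^s)-E(u_t)=:e(s).
\]
Since $E(u_t^s)=(1-t)E(\phi_0^s)+tE(\phi_1^s)$, the function $e$ is a polynomial with $e(0)=0$. Also $|e''|\leq n$, because
\[
\frac{d^2}{ds^2}E(\phi_i^s)=n\int_Mf_i\,dd^cf_i\wedge\omega_{i,s}^{n-1}.
\]
The inequality $e(s)\leq s\int_MJ_t^\pm\omega_t^n$ holds for both signs of $s$, which forces $\int_MJ_t^\pm\omega_t^n=e'(0)$. Hence $J_t^+=J_t^-$ almost everywhere for $\omega_t^n$, and
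\[
\int_M|u_t^s-u_t-sJ_t|\,\omega_t^n\leq\int_M|\xi^s-sJ_t|\,\omega_t^n=se'(0)-e(s)\leq\frac n2s^2 .
\]
As $|\xi^s|\leq|s|$, it follows that $\xi^s/s\to J_t$ in $L^2(\omega_t^n)$. Now (F3) gives the limit of $d(u^s_t,u_t)/|s|$.

Finally, by concavity $J^+$ is superadditive and positively homogeneous in $F$. We have just shown that $J_t^+(-F)=-J_t^-(F)=-J_t^+(F)$ almost everywhere. So $J_t$ is linear in $F$.
\end{proof}

Let $\tilde\omega=\pi^*\omega+\i dw\wedge d\bar w$. Let $\cQ$ be the set of continuous functions $v$ on $M\times[0,1]$ such that $v$ is uniformly Lipschitz in $t$, $dd^cv\geq-C\tilde\omega$ on $M\times U$ for some $C$, and $v_0,v_1$ have bounded Laplacian. Such a function is semiconvex in $t$, so $\dot v_0$ and $\dot v_1$ exist. Put
\[
\cA=\cQ-\cQ .
\]
The square of a nonnegative element of $\cQ$ is in $\cQ$, so $\cA$ is an algebra. It contains the smooth functions and all $u^s$.

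For $v,v'\in\cA$, the measures $dd^cv\wedge T$ and
\[
\Gamma(v,v')=\i\p v\wedge\bar\p v'\wedge T,\qquad \Gamma(v)=\Gamma(v,v)\geq0,
\]
are defined on $M\times U$ by local regularization \cite{BT82}. The Leibniz rule and the Cauchy-Schwarz inequality hold for them, and so does integration by parts when one factor has compact support. Let $t_*$ denote push-forward to $(0,1)$, and set
\[
N_v(t)=\int_Mv_t\,\omega_t^n .
\]
With our normalization of $U$ we have $t_*(v\,\Gamma(t))=N_v\,dt$. Integrals without a specified domain are over $M\times U$.

\begin{lem}\label{L-green}
For $v,v'\in\cA$, the measures $dd^cv\wedge T$ and $\Gamma(v,v')$ have finite mass, and the following hold.
\begin{enumerate}
\item[(a)] $\displaystyle\int dd^cv\wedge T=\Big[\int_M\big(\dot v_i\,\omega_i^n+n\,\dot u_i\,dd^cv_i\wedge\omega_i^{n-1}\big)\Big]_0^1$.
\item[(b)] If $v_0=v_1=0$, then $\displaystyle\int\Gamma(v,v')=-\int v\,dd^cv'\wedge T$.
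\item[(c)] $\displaystyle N_v(b)-N_v(0)=\int_{\{t<b\}}\Re\Gamma(v,t)$ for $0\leq b\leq1$.
\item[(d)] If $v_0=0$, then $\sup_t\|v_t\|^2_{u_t}\leq4I(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
The measure $t_*(\pi^*\omega\wedge T)$ is the second derivative of
\[
t\longmapsto\sum_{j=0}^{n-1}\int_Mu_t\,\omega_t^j\wedge\omega^{n-j},
\]
and this function is Lipschitz since $\dot u$ is bounded. Hence $\tilde\omega\wedge T$ has finite mass.

Let $v\in\cQ$. Then $N_v$ is continuous on $[0,1]$, and $N_v''=t_*(dd^cv\wedge T)$ as distributions. Integration by parts on $M$ gives
\[
N_v(t)-N_v(0)=\int_M(v_t-v_0)\,\omega_t^n+\sum_{j=0}^{n-1}\int_M(u_t-u_0)\,dd^cv_0\wedge\omega_t^j\wedge\omega_0^{n-1-j}.
\]
Divide by $t$, and use \eqref{E-weak} and the $L^1$ convergence of $(v_t-v_0)/t$. We find that $N_v'(0)$ exists and equals the term $i=0$ in (a). Likewise $N_v'(1)$ is the term $i=1$. Since $dd^cv\wedge T\geq-C\tilde\omega\wedge T$, the function $N_v$ becomes convex after adding a Lipschitz convex function. So $dd^cv\wedge T$ has finite mass, with integral $N_v'(1)-N_v'(0)$. This proves (a). The finiteness of $\Gamma$ follows from
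\begin{equation}\label{E-gamma}
\Gamma(v)=\tfrac12dd^c(v^2)\wedge T-v\,dd^cv\wedge T .
\end{equation}

Suppose that $v_0=0$. Let $0\leq\theta(t)\leq 1$ be a cutoff which equals $1$ near $t=0$, vanishes for $t\geq\epsilon$, and has $|\theta'|\leq2/\epsilon$. Since $|v|\leq Ct$,
\begin{equation}\label{E-cut}
I(\theta v)\leq2\int_{\{t<\epsilon\}}\Gamma(v)+2\int_0^\epsilon(\theta')^2N_{v^2}\,dt\longrightarrow0\qquad(\epsilon\to0).
\end{equation}
The same holds at $t=1$ if $v_1=0$. This reduces (b) to the case of compact support.

For $\theta\in C_c^\infty(0,1)$, apply (b) to $\theta v$ and the pluriharmonic function $t$. This gives $\int_0^1\theta'N_v\,dt+\int\theta\,\Gamma(v,t)=0$, and (c) follows. Finally, (c) and the Cauchy-Schwarz inequality give
\[
N_{v^2}(b)\leq2I(v)^{1/2}\Big(\int_0^1N_{v^2}\,dt\Big)^{1/2}
\]
when $v_0=0$. This implies (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-jacobi} (2) and (3)]
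Let $\Omega_s=\pi^*\omega+dd^cu^s$. By \eqref{E-hcma} we have $dd^c(u^s-u)\wedge T=\Omega_s\wedge T\geq0$. Write $\omega_{i,s}^n=\rho_i^s\,\omega_i^n$ and $\rho_i'=\p_s\rho_i^s|_{s=0}$, so that $\rho_i'\,\omega_i^n=n\,dd^cf_i\wedge\omega_i^{n-1}$. Lemma \ref{L-green} (a) gives
\[
\int\Omega_s\wedge T=\Big[\int_M\big(\dot u_i^s-\dot u_i+s\,\dot u_i\rho_i'\big)\,\omega_i^n\Big]_0^1 .
\]
By \eqref{E-mean} we have $[\int_M(\dot u_i^s\rho_i^s-\dot u_i)\,\omega_i^n]_0^1=0$. We subtract this and use \eqref{E-lip} to get
\[
\int\Omega_s\wedge T=-\Big[\int_M\big((\dot u_i^s-\dot u_i)(\rho_i^s-1)+\dot u_i(\rho_i^s-1-s\rho_i')\big)\,\omega_i^n\Big]_0^1=O(s^2).
\]
Thus the difference quotients $v^s=(u^s-u)/s\in\cA$ satisfy
\begin{equation}\label{E-mass}
|v^s|\leq1,\qquad v_i^s=f_i,\qquad \int|dd^cv^s\wedge T|=O(|s|).
\end{equation}
Letting $s\downarrow0$ and using dominated convergence, we obtain (2).

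By \eqref{E-gamma}, \eqref{E-mass} and Lemma \ref{L-green} (a),
\[
\begin{split}
I(v^s)={}&\Big[\int_Mf_i\Big(\frac{\dot u_i^s-\dot u_i}s+\dot u_i\rho_i'\Big)\omega_i^n\Big]_0^1\\
&+\Big[n\int_M\dot u_i\,\i\p f_i\wedge\bar\p f_i\wedge\omega_i^{n-1}\Big]_0^1+O(|s|).
\end{split}
\]
By \eqref{E-lip}, the first bracket differs by $O(|s|)$ from the difference quotient at $0$ of
\[
\frac d{ds}D(\Phi+sF)=\Big[\int_Mf_i\,\dot u_i^s\rho_i^s\,\omega_i^n\Big]_0^1 .
\]
Theorem \ref{T-estimate} and \eqref{E-hess} therefore give $I(v^s)\to\Hess D(F,F)$.

Let $v\in\cA$ have boundary values $F$. By Lemma \ref{L-green} (b) and \eqref{E-mass}, we have $\int\Gamma(v-v^s,v^s)=O(|s|)$. Hence
\[
I(v)-\Hess D(F,F)=\lim_{s\to0}I(v-v^s)\geq0 .
\]
This identifies the infimum. The last inequality in (3) follows from Lemma \ref{L-green} (d) applied to $v-v^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-curv}]
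If $\psi_k\in\cH$ decrease to $\psi$, then by Theorem \ref{T-estimate} the corresponding functions $Q_k$ converge to $Q$ in $C^2$ near $\phi$ on every finite dimensional affine subspace. So we may assume that $\psi\in\cH$, and we take $\Phi=(\psi,\phi)$. Then $\Omega$ has bounded coefficients and $u$ is $C^1$ \cite{Chen}.

We claim that if $v,v'\in\cA$ have boundary values $(0,f)$ and $(0,h)$, then
\begin{equation}\label{E-poisson}
\Im\int\Gamma(v,v')=\int_M\dot u_1\{f,h\}_\phi\,\omega_\phi^n=Q'(\{f,h\}_\phi).
\end{equation}
By Lemma \ref{L-green} (b), the left side depends only on the boundary values. So take $v'=h$ for $t\geq1/2$, and $v=\theta(t)f$, where $\theta$ increases from $0$ to $1$ on $[1-\epsilon,1]$. Then
\[
\Gamma(v,v')=\theta\,\Gamma(f,h)+\theta'f\,\Gamma(t,h).
\]
The integral of the first term tends to $0$ with $\epsilon$. Expanding $\Omega^n$ gives
\[
\Gamma(t,h)=-\i dw\wedge d\bar w\wedge n\i\p\dot u_t\wedge\bar\p h\wedge\omega_t^{n-1}.
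\]
After an integration by parts on $M$, the imaginary part of the second integral is
\[
\frac n2\int_0^1\theta'(t)\int_M\dot u_t\,df\wedge dh\wedge\omega_t^{n-1}\,dt .
\]
Since $\frac n2df\wedge dh\wedge\omega_\phi^{n-1}=\{f,h\}_\phi\,\omega_\phi^n$, letting $\epsilon\to0$ proves \eqref{E-poisson}.

Now let $k,l\in\cA$ vanish near $t=0$, with $k_1=f$ and $l_1=h$. The Leibniz rule gives
\[
\Gamma(tk)=t^2\Gamma(k)+\Re\Gamma(tk^2,t),\qquad t^{-2}\Gamma(t^3l)=t^4\Gamma(l)+3\Re\Gamma(t^3l^2,t).
\]
By Lemma \ref{L-green} (c),
\[
\int t^2\Gamma(k)=I(tk)-\|f\|_\phi^2 .
\]
The same identity for $l$ gives
\[
\int t^{-2}\Gamma(t^3l)\leq\int t^2\Gamma(l)+3\|h\|^2_\phi=I(tl)+2\|h\|_\phi^2 .
\]
Apply \eqref{E-poisson} to $k$ and $t^3l$. The Cauchy-Schwarz inequality yields
\[
\big(Q'(\{f,h\}_\phi)\big)^2\leq\big(I(tk)-\|f\|_\phi^2\big)\big(I(tl)+2\|h\|_\phi^2\big),
\]
and both factors are nonnegative. By Theorem \ref{T-jacobi} (3) and \eqref{E-cut}, the infima of $I(tk)$ and $I(tl)$ are $\Hess Q(f,f)$ and $\Hess Q(h,h)$. This proves the theorem.
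\end{proof}

\section{The example}

In this section we prove Theorem \ref{T-main} (2). We construct a geodesic which is stationary on a circle, so that a perturbation inside the circle is not felt outside. Raising one end point by $s$ near the circle creates an interaction of size at least $cs$. The interaction is never negative, so it cannot be differentiable at $s=0$.

We use the following description of the initial velocity \cite{DR}, \cite[Section 2.2]{Darvas15}. If $P_M(\phi_0,\phi_1-\tau)$ is the largest $\omega$-plurisubharmonic function below $\min(\phi_0,\phi_1-\tau)$, then
\begin{equation}\label{E-level}
\{\dot u_0\geq\tau\}=\{P_M(\phi_0,\phi_1-\tau)=\phi_0\}.
\end{equation}
Below, $\D$ is the Euclidean Laplacian on $\C$.

\subsection*{Step 1: two functions on the plane}
Let $S$ be the unit circle, and let
\[
H_0=\{|z|\leq\tfrac14\},\qquad H_1=\{|z-\tfrac12|\leq\tfrac18\}.
\]
Let $H_i^*$ be the reflection of $H_i$ in $S$, so that $H_0^*=\{|z|\geq4\}$. Put $K_i=H_i\cup H_i^*$ and $W=\C\setminus(K_0\cup K_1)$.

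Let $\alpha_i$ be the harmonic function on $W$ with boundary values $0$ on $\p K_i$, $1$ on $\p H_{1-i}$, and $-1$ on $\p H_{1-i}^*$. It is odd under the reflection, so its zero set in $\overline W$ is $S\cup\p K_i$. By Hopf's lemma it has no critical point on $S\cup\p W$, and hence it has finitely many critical points. Choose $0\leq\beta_i\in C_c^\infty(W\setminus S)$ equal to $|z-z_0|^2$ near each critical point $z_0$. For small $\epsilon>0$, the function $b_i=\alpha_i^2+\epsilon\beta_i$ satisfies
\[
b_i\geq0,\quad \D b_i>0\ \text{ on }\overline W,\qquad \{b_i=0\}=S\cup\p K_i,\qquad db_i=0\ \text{ on }\p K_i .
\]

Extend $b_1-b_0$ to a smooth function $b$ on $\C$ with $b>0$ on $K_0$, $b<0$ on $K_1$, and $b=1$ for $|z|\geq5$. Using a partition of unity, extend $\D b_0$ to a smooth function $\sigma>\max(0,-\D b)$ on $\C$, and solve $\D\psi_0=\sigma$. Let $q=A(|z|^2-49)$ with $A$ large. We replace $\psi_0$ by its regularized maximum with $q$ on $|z|\leq9$, and by $q$ outside this disc. This does not change $\psi_0$ on $|z|\leq6$, and it makes $\psi_0=q$ for $|z|\geq8$. Put $\psi_1=\psi_0+b$. Both $\psi_0$ and $\psi_1$ are smooth and strictly subharmonic. Define
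\[
P=\psi_i\ \text{ on }K_i,\qquad P=\psi_0-b_0=\psi_1-b_1\ \text{ on }W .
\]
Then $P$ is $C^{1,1}$, subharmonic on $\C$ and harmonic on $W$. Moreover
\begin{equation}\label{E-touch}
P\leq\min(\psi_0,\psi_1)\ \text{ on }\C,\qquad P=\psi_0=\psi_1\ \text{ on }S .
\end{equation}

Choose smooth functions $f,h,\chi$ with values in $[0,1]$ as follows:
\begin{itemize}
\item $f=1$ on $O=\{|z|<\frac13\}$, with support in $\{|z|<\frac12\}$;
\item $h=1$ near $S$, with support in $\{\frac34<|z|<\frac43\}\subset W$;
\item $\chi=1$ on $\{\frac72\leq|z|\leq5\}$, with support in $\{3<|z|<6\}$.
\end{itemize}
For small $r,s$ and any $\tau\in\R$, let $P_\tau^{r,s}$ be the largest subharmonic function on $\C$ which lies below both obstacles
\[
\psi_0+rf+sh\qquad\text{and}\qquad\psi_1-\tau .
\]
By the standard regularity theory for the obstacle problem (see \cite{Caff, DR}), $P_\tau^{r,s}$ has locally bounded Laplacian. It is harmonic off the contact set, and on the set where it touches an obstacle its Laplacian equals that of the obstacle almost everywhere. Put
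\[
\xi^{r,s}=\sup\{\tau:P_\tau^{r,s}=\psi_0+rf+sh\},\qquad \Psi(r,s)=\int_\C\chi\,\xi^{r,s}\,\D\psi_0 .
\]

\subsection*{Step 2: transfer to $M$}
Every K\"ahler class contains a metric which is flat near a point, and scaling $\omega$ together with the potentials multiplies $d$ by a constant. We therefore drop the normalization of the volume and assume that $M$ contains a chart
\[
\{(z,z')\in\C\times\C^{n-1}:|z|,|z'|<6R\},\qquad \omega=dd^c(q(z)+|z'|^2),
\]
with $R$ as large as we wish. Let $0\leq\zeta_j\leq1$ be a radial cutoff, in $z$ or in $z'$, which equals $1$ up to radius $(j-\frac12)R$ and vanishes from radius $jR$ on, with first and second derivatives $O(1/R)$. If $n=1$ we read $\zeta_j(z')=1$. Define
\[
\phi_0^{r,s}=\zeta_4(z')(\psi_0-q+rf+sh),\qquad \phi_1=1+\zeta_4(z')(\psi_1-q-1),
\]
extended by the constants $0$ and $1$. For $R$ large and $r,s$ small, these functions lie in $\cH$. We claim that for every $\tau$,
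\begin{equation}\label{E-transfer}
P_M(\phi_0^{r,s},\phi_1-\tau)=P_\tau^{r,s}-q\qquad\text{on }\{|z|,|z'|\leq R\}.
\end{equation}

Let $c=\min(0,1-\tau)$. The function $\min(\phi_0^{r,s},\phi_1-\tau)$ equals $c$ outside $\{|z|\leq8,\ |z'|\leq4R\}$. It differs from $c$ by at most a constant $N$ independent of $R$ and $\tau$. For $R$ large, $q+c-N\zeta_1(z)$ is subharmonic and lies below both planar obstacles. Hence $P_\tau^{r,s}=q+c$ for $|z|\geq R$. For $R$ large, the functions
\[
v_1=c-N\zeta_1(z)\zeta_5(z'),\qquad v_2=P_\tau^{r,s}-q-2N(1-\zeta_2(z'))
\]
are $\omega$-plurisubharmonic and lie below $\min(\phi_0^{r,s},\phi_1-\tau)$, the first on $M$ and the second on $\{|z|,|z'|<3R\}$. We have $v_2\leq v_1$ where $|z|\geq R$ or $|z'|\geq2R$. So $\max(v_1,v_2)$ extends by $v_1$ to a competitor on $M$, and this gives ``$\geq$'' in \eqref{E-transfer}.

The competitor $v_1$ also shows that the envelope on $M$ equals $c$ for $|z|\geq R$. Fix $z'$ with $|z'|\leq R$. Then the sum of $q$ and this envelope extends by $q+c$ to a subharmonic function on $\C$ below both planar obstacles. This gives ``$\leq$''.

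By \eqref{E-level} and \eqref{E-transfer}, the geodesic from $\phi_0^{r,s}$ to $\phi_1$ has $\dot u_0=\xi^{r,s}(z)$ on $\{|z|,|z'|\leq R\}$. Take
\[
f_1=\zeta_1(z')\chi,\qquad f_2=\zeta_4(z')f,\qquad f_3=\zeta_4(z')h .
\]
By Lemma \ref{L-first}, the derivative of $D(\cdot,\phi_1)$ at $\phi_0^{r,s}$ in the direction $f_1$ is a fixed negative multiple of $\Psi(r,s)$. So $\Psi$ is $C^{1,1}$ by Theorem \ref{T-estimate}. It remains to prove that
\[
\gamma(s)=\p_r\Psi(0,s)
\]
is not differentiable at $0$.

\subsection*{Step 3: $\gamma\geq0$ and $\gamma(0)=0$}
The envelope $P_\tau^{r,s}$ is nondecreasing in $r$, and $f=0$ on the support of $\chi$. Hence $\xi^{r,s}$ is nondecreasing in $r$ there, and $\gamma(s)\geq0$ for all small $s$ of either sign.

Let $s=0$ and $r\geq0$. By \eqref{E-touch}, the function $P+\min(0,-\tau)$ is a competitor which equals the lower of the two obstacles on $S$. So $P_\tau^{r,0}\geq P_\tau^{0,0}$, with equality on $S$. The function equal to $P_\tau^{0,0}$ for $|z|\leq1$ and to $P_\tau^{r,0}$ for $|z|\geq1$ is therefore subharmonic. It lies below the obstacles for $r=0$. Hence $P_\tau^{r,0}=P_\tau^{0,0}$ on $|z|\geq1$, for every $\tau$. This gives $\Psi(r,0)=\Psi(0,0)$, and so $\gamma(0)=0$.

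\subsection*{Step 4: a linear lower bound for $s>0$}
Let $\eta$ be the continuous function which equals $i$ on $K_i$ and is harmonic on $W$. Let $K$ be the union of $\{|z-\frac12|\leq\frac17\}$ and its reflection. Then $K\subset\{\frac13<|z|<3\}$ is a neighborhood of $K_1$, and $\eta\leq1-\kappa$ on $\C\setminus K$ for some $\kappa\in(0,1)$. Let $s>0$ be small, and let
\[
-s/2<\tau<-s/4,\qquad 0\leq r<\kappa s/4 .
\]
The constants $c_j>0$ below are independent of $r$, $s$ and $\tau$.

We have $P_\tau^{0,s}-P\leq|\tau|\eta$ on $K_0\cup K_1$, and hence everywhere by the maximum principle. Also $P\leq P_\tau^{r,s}\leq P_\tau^{0,s}+r$. Therefore
\begin{equation}\label{E-gap}
0\leq P_\tau^{r,s}-P\leq(1-\kappa)|\tau|+r<|\tau|<s\qquad\text{on }\C\setminus K .
\end{equation}
In particular $P_\tau^{r,s}$ does not touch $\psi_1-\tau$ outside $K$.

Let $Z=\{|z|<\frac{15}4\}\setminus K$, which is a connected open set. On the compact set $\overline Z\setminus O\subset W$, the function $b_0$ vanishes only on $S$, and $h=1$ near $S$. So for small $s$ we have $\psi_0+sh-P=b_0+sh\geq s$ on this set. By \eqref{E-gap}, the part in $Z$ of the contact set of $P_\tau^{r,s}$ is
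\[
Y=\{z\in O:P_\tau^{r,s}=\psi_0+r\}.
\]
On $O$ we have $\D P_\tau^{r,s}=1_Y\D\psi_0$. Test this identity with a fixed cutoff supported in the interior of $H_0$, where $P_\tau^{r,s}=\psi_0+O(s)$. We find that $Y\cap H_0$ has area at least $c_1$.

Consider $v=P_\tau^{r,s}-P_\tau^{0,s}$. It is continuous, it satisfies $0\leq v\leq r$, it equals $r$ on $Y$, and it is superharmonic on $Z\setminus Y$. So it is superharmonic on $Z$. The weak Harnack inequality gives
\[
\inf_{|z|=7/2}v\geq c_2\int_{H_0}v\geq c_1c_2\,r .
\]
For $|z|\geq4$ both envelopes equal $P=\psi_0$, so $v=0$ there. For $|z|>3$,
\[
\D v=\big(1_{\{\xi^{r,s}\geq\tau\}}-1_{\{\xi^{0,s}\geq\tau\}}\big)\D\psi_0\geq0 .
\]
By Green's formula, the mean of $v$ over the circle $|z|=7/2$ is
\[
\frac1{2\pi}\int_{7/2<|z|<5}\log\frac{2|z|}7\,\D v .
\]
It follows that $\int_\C\chi\,\D v\geq c_3r$. Finally,
\[
\Psi(r,s)-\Psi(0,s)=\int_\R\Big(\int_\C\chi\,\big(1_{\{\xi^{r,s}\geq\tau\}}-1_{\{\xi^{0,s}\geq\tau\}}\big)\D\psi_0\Big)d\tau\geq\frac{c_3}4\,rs ,
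\]
because the inner integral is nonnegative for every $\tau$ and is at least $c_3r$ on $(-s/2,-s/4)$. Thus $\gamma(s)\geq c_3s/4$ for small $s>0$.

By Step 3, $\gamma$ has a minimum at $0$ with value $0$. If it were differentiable there, we would have $\gamma(s)=o(s)$, a contradiction. This proves Theorem \ref{T-main} (2). \qed

\section{Discussions}

We now deduce Theorem \ref{T-main} (1) from Theorem \ref{T-estimate}. Let $\|F\|_{V_\Phi}<1/2$, and let $G_1,\dots,G_m\in V_\Phi$ have norm at most $1$. Fix a simplex $\Sigma\subset\{\sum|s_j|\leq1/2\}$ with $0$ in its interior. The family $\Phi+F+\sum s_jG_j$ satisfies the hypotheses of Theorem \ref{T-estimate} with $B=1$, and its distances are at most $d(\Phi)+C$.

So $D$ is $C^2$ on every finite dimensional affine slice of the ball. Its directional derivatives define a linear form $D'$ and a symmetric bilinear form $D''$ at each point. The case $m=3$ bounds both by $C(n)(1+d(\Phi))$. It also gives
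\[
\big|D''_{F+\lambda G_3}(G_1,G_2)-D''_F(G_1,G_2)\big|\leq C(n)(1+d(\Phi))\,|\lambda|
\]
for $|\lambda|$ below an absolute constant. Subdividing segments gives the Lipschitz bound on the whole ball. Taylor's formula along lines then shows that $D'$ and $D''$ are Fr\'echet derivatives. This completes the proof of Theorem \ref{T-main}.

The constant grows only linearly with the distance, so the result survives when one point goes to infinity. The following is the analogue of the $C^2$ regularity of Busemann functions on Hadamard manifolds \cite{HI}. It requires no regularity of the ray.

\begin{cor}
Let $\psi_T$, $T\geq0$, be a unit speed geodesic ray in $\cE^2$, and let $\beta=\lim_{T\to\infty}(d(\psi_T,\cdot)-T)$. For every $\phi\in\cE^2$, the function $f\mapsto\beta(\phi+f)$ is $C^{2,1}$ on the ball $\|f\|_{V_\phi}<1/2$, with derivative bounds depending only on $n$. If $\phi\in\cH$ and $f,h$ are smooth, then
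\[
\big(\beta'(\{f,h\}_\phi)\big)^2\leq\Hess\beta(f,f)\,\Hess\beta(h,h).
\]
\end{cor}

\begin{proof}
Let $\ell=d(\psi_T,\cdot)$ and $Q=\ell^2/2$. Then $\ell'=Q'/\ell$ and $\ell''=(Q''-\ell'\otimes\ell')/\ell$. By Theorem \ref{T-main}, the forms $\ell'$ and $\ell''$ and the Lipschitz constant of $\ell''$ are bounded by $C(n)$ for large $T$. Hence $\ell-T\to\beta$ in $C^2$ on finite dimensional slices, and the bounds pass to $\beta$. Fr\'echet differentiability follows as above. For the last statement, divide the inequality of Theorem \ref{T-curv} by $\ell^2$ and let $T\to\infty$.
\end{proof}

A norm stronger than Mabuchi's is necessary in these statements. Let $\psi,\phi\in\cH$ with $\phi-\psi$ nonconstant. Then $\dot u_1$ is nonconstant by (F3), so there are smooth functions $\theta,x$ with $Q'(\{\theta^2,x\}_\phi)\neq0$. For $f=\theta\cos\lambda x$ and $h=\theta\sin\lambda x$ we have $\{f,h\}_\phi=\frac\lambda2\{\theta^2,x\}_\phi$. Letting $\lambda\to\infty$ in Theorem \ref{T-curv} shows that $\Hess Q$ is unbounded on $L^2(\omega_\phi^n)$.

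Our estimate needs the potentials of the family to differ by bounded functions, and our example is far from generic. This leaves two problems open.

\begin{prob}
Does Theorem \ref{T-estimate} hold for every simplex in $\cE^2\times\cE^2$, with $B$ replaced by its diameter for $d$? Is $d^2$ of class $C^3$ along real analytic families of real analytic K\"ahler potentials?
\end{prob}

\begin{thebibliography}{99}

\bibitem{BT76} E. Bedford, B. A. Taylor, \emph{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976), 1--44.

\bibitem{BT82} E. Bedford, B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982), 1--40.

\bibitem{BB} R. Berman, S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010), 337--394.

\bibitem{Bern} B. Berndtsson, \emph{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. 200 (2015), 149--200.

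\bibitem{BK} Z. B{\l}ocki, S. Ko{\l}odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007), 2089--2093.

\bibitem{Caff} L. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem{CC} E. Calabi, X. X. Chen, \emph{The space of K\"ahler metrics II}, J. Differential Geom. 61 (2002), 173--193.

\bibitem{Chen} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. 56 (2000), 189--234.

\bibitem{CFH} X. X. Chen, M. Feldman, J. Hu, \emph{Geodesic convexity of small neighborhood in the space of K\"ahler potentials}, J. Funct. Anal. 279 (2020), 108603.

\bibitem{CTW} J. Chu, V. Tosatti, B. Weinkove, \emph{On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE 3 (2017), Paper No. 15.

\bibitem{Darvas15} T. Darvas, \emph{The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015), 182--219.

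\bibitem{Darvas17} T. Darvas, \emph{The Mabuchi completion of the space of K\"ahler potentials}, Amer. J. Math. 139 (2017), 1275--1313.

\bibitem{Darvas19} T. Darvas, \emph{Geometric pluripotential theory on K\"ahler manifolds}, Contemp. Math. 735 (2019), 1--104.

\bibitem{DL} T. Darvas, L. Lempert, \emph{Weak geodesics in the space of K\"ahler metrics}, Math. Res. Lett. 19 (2012), 1127--1135.

\bibitem{DR} T. Darvas, Y. A. Rubinstein, \emph{Kiselman's principle, the Dirichlet problem for the Monge-Amp\`ere equation, and rooftop obstacle problems}, J. Math. Soc. Japan 68 (2016), 773--796.

\bibitem{DNL} E. Di Nezza, C. H. Lu, \emph{Geodesic distance and Monge-Amp\`ere measures on contact sets}, arXiv:2112.09627.

\bibitem{Donaldson} S. K. Donaldson, \emph{Symmetric spaces, K\"ahler geometry and Hamiltonian dynamics}, Amer. Math. Soc. Transl. Ser. 2, 196 (1999), 13--33.

\bibitem{He} W. He, \emph{On the space of K\"ahler potentials}, Comm. Pure Appl. Math. 68 (2015), 332--343.

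\bibitem{HI} E. Heintze, H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. 12 (1977), 481--491.

\bibitem{Lempert} L. Lempert, \emph{The principle of least action in the space of K\"ahler potentials}, arXiv:2009.09949.

\bibitem{LV} L. Lempert, L. Vivas, \emph{Geodesics in the space of K\"ahler metrics}, Duke Math. J. 162 (2013), 1369--1381.

\bibitem{Mabuchi} T. Mabuchi, \emph{Some symplectic geometry on compact K\"ahler manifolds I}, Osaka J. Math. 24 (1987), 227--252.

\bibitem{RWN} J. Ross, D. Witt Nystr\"om, \emph{On the maximal rank problem for the complex homogeneous Monge-Amp\`ere equation}, Anal. PDE 12 (2019), 493--503.

\bibitem{Semmes} S. Semmes, \emph{Complex Monge-Amp\`ere and symplectic manifolds}, Amer. J. Math. 114 (1992), 495--550.

\bibitem{XY} X. Xiao, Q. Yao, \emph{Spatial degeneracy along weak geodesics in the space of K\"ahler potentials}, arXiv:2611.00744.

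\end{thebibliography}

\end{document}
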